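\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Frob}{{\rm Frob}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\PSU}{{\rm PSU}}
\newcommand{\rk}{{\rm rk}\,}
\newcommand{\tr}{{\rm tr}}

\begin{document}
\title{{\bf On geometric families of Galois representations with linear and unitary images in every characteristic}}
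\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct non-selfdual geometric families of Galois representations over $\Q(t)$ with coefficients in certain CM subfields of the $m$-th cyclotomic field, in every dimension $n\ge m^5$. Their residual image is a full special linear or special unitary group at every prime outside an explicit finite set, and the primes above $2$ are never excluded. Using the recent zero-free half-plane for Dedekind zeta functions, we deduce that $\SL_n(q)$, $\SU_n(q)$ and their simple quotients are Galois groups over $\Q$ for every prime power $q$, even or odd, and every $n\ge C(\log q)^A$, where $C$ and $A$ are absolute constants.
\end{abstract}

\section{Introduction}

This paper is concerned with the existence of non-selfdual compatible families of Galois representations with large image, and with the finite simple groups that they realize over $\Q$.

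Dieulefait and Vila \cite{DV1,DV2,DV3} studied such families in dimensions three and four, with imaginary quadratic coefficients. Under suitable hypotheses they showed that the residual image is a full linear or unitary group for almost every prime, and they applied this to the inverse Galois problem. The application is limited by the supply of families. In dimension four they had a single geometric example, and a quadratic coefficient field only gives groups over $\F_p$ and $\F_{p^2}$.

Over an arbitrary finite field $\F_q$, linear and unitary groups were realized over $\Q$ by V\"olklein \cite{V1,V2}, and then by Dettweiler and Reiter \cite{DR} by means of the middle convolution of Katz \cite{K2}; see also \cite{MM}. Their general results require the dimension to be at least of the order of $\varphi(q-1)$ or $\varphi(q+1)$. The reason is that the field is generated by an eigenvalue of a local monodromy, and all Galois conjugates of that eigenvalue must occur. Moreover, one usually obtains a simple group only when $n$ is prime to $q\mp1$. Nesterov \cite{Ne} has recently obtained further series of simple groups of type $A$.

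We reduce the dimension needed to a power of $\log q$, with no congruence condition on $n$ and no restriction on the characteristic. The finite field will be generated by Gaussian periods of small conductor, and not by roots of unity. Quadratic twists, and convolution with the quadratic character, are the usual operations defined over $\Q$, but they degenerate in characteristic two. We replace them by a single multiplicative convolution with a hypergeometric sheaf whose local eigenvalues have odd order.\\

\noindent{\bf The Setup: the coefficient fields.}\\

Call a pair $(m,H)$ {\it admissible} if $m>1$ is odd and $H\subset(\Z/m)^*$ is a cyclic subgroup of odd squarefree order $h$ which fixes no nonzero element of $\Z/m$. Then $m\ge7$ and $3\le h<m/2$. We put
$$K=\Q(\zeta_m)^H .$$
This is a CM field, since $-1\notin H$, and its only roots of unity are $\pm1$. For a prime $\lambda$ of $K$ we write $\OO_\lambda$ for the completed ring of integers, $\F_\lambda$ for the residue field and $p$ for its characteristic. The group $\SU_n(q)$ is the usual subgroup of $\SL_n(\F_{q^2})$.

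We also fix two primes $\ell_0>\ell_\infty$ in $\{3,5,17\}$. Any given $p$ can be avoided by this choice.

Let $U$ be a dense open subset of $\PP^1_\Q$. A family of $\lambda$-adic representations of $\pi_1(U)$ is {\it compatible} if, away from finitely many residue characteristics, the characteristic polynomials of Frobenius elements lie in $K[T]$ and are independent of $\lambda$. It is {\it geometric} if, up to a Tate twist, its members are subquotients of the cohomology of a family of varieties over $U$.

\begin{teo}\label{teo:main}
Let $(m,H)$ be admissible and let $n\ge m^5$. There are a dense open $U\subset\PP^1_\Q$ and a geometric compatible family
$$\rho_\lambda:\pi_1(U)\longrightarrow\SL_n(\OO_\lambda),\qquad\lambda\nmid m\ell_0\ell_\infty,$$
pure of weight zero, with the following property. For every such $\lambda$, the groups $\pi_1(U)$ and $\pi_1(U_{\bar\Q})$ have the same image under $\bar\rho_\lambda$, and this image is
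\begin{enumerate}
\item[(i)] $\SL_n(\F_\lambda)$, if $\bar\lambda\neq\lambda$;
\item[(ii)] a conjugate of $\SU_n(q)$, where $q^2=|\F_\lambda|$, if $\bar\lambda=\lambda$.
\end{enumerate}
\end{teo}

Thus the residual image is as large as possible at every prime not dividing $m\ell_0\ell_\infty$. The bound on $n$ does not involve $\lambda$. To reach a given finite field it therefore suffices to find an admissible pair of small conductor in which $p$ decomposes in the right way.

\begin{cor}\label{cor:all}
There are absolute constants $C$ and $A$ such that, for every prime power $q$ and every integer
$$n\ge C(\log q)^A,$$
the groups $\SL_n(q)$, $\SU_n(q)$, $\PSL_n(q)$ and $\PSU_n(q)$ are Galois groups of regular extensions of $\Q(t)$. In particular they are Galois groups over $\Q$.
\end{cor}

For instance, $\PSL_n(2^d)$ and $\PSU_n(2^d)$ are realized as soon as $n$ exceeds a fixed polynomial in $d$. One can also fix the dimension and the exponent and let the characteristic vary, as in \cite{DV1,DV2}.

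\begin{cor}\label{cor:density}
Fix $d\ge1$, and let $n$ be sufficiently large in terms of $d$. Then $\SL_n(p^d)$ and $\SU_n(p^d)$ are both Galois groups of regular extensions of $\Q(t)$ for all primes $p$ outside a set of upper density at most $\exp(-n^{1/11})$.
\end{cor}

\noindent Remarks:\\
1- Theorem \ref{teo:main} depends on the classification of finite simple groups, through Theorem \ref{teo:GS}. Corollary \ref{cor:all} depends in addition on the preprints of 2026 quoted in Theorem \ref{teo:qrh}. These are not used for Theorem \ref{teo:main} or for Corollary \ref{cor:density}.\\
2- We do not reach all $q$ in a fixed dimension, and we obtain nothing in dimension four. Unlike the families of \cite{DV3}, ours have repeated Hodge-Tate weights.

\section{Previous results and tools}

Let $\cF$ be a sheaf on $\C^*$ which is a middle extension, that is, the direct image of a local system on a dense Zariski open subset. For $s\in\PP^1(\C)$ we write $\cF_{(s)}$ for its generic stalk, endowed with the local monodromy $T_s$. The {\it drop} at $s$ is the rank of $T_s-1$, and $\Delta(\cF)$ denotes the sum of the drops at the points of $\C^*$. The Euler characteristic of $\cF$ on $\C^*$ is $-\Delta(\cF)$.

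\subsection{A hypergeometric sheaf}

Put $r=\ell_0-1$, so that $r$ is $4$ or $16$. The polynomials
$$P_0=\Phi_{\ell_0},\qquad P_\infty=\Phi_{\ell_\infty}^{\,r/(\ell_\infty-1)}$$
have degree $r$ and constant term $1$. We use the hypergeometric motive over $\Q$ attached to them; see \cite[Ch.~8]{K1}, \cite{BCM} and \cite{RV}.

\begin{teo}\label{teo:hyp}
There is a geometric compatible family of lisse $\Q_p$-sheaves of rank $r$ on $\PP^1_\Q\setminus\{0,1,\infty\}$, with rational Frobenius traces and pure of an odd weight $w$, whose monodromy group is generated by the companion matrices of $P_0$ and $P_\infty$. The local monodromies at $0$ and $\infty$ have characteristic polynomials $P_0$ and $P_\infty$, and the one at $1$ is a transvection.
\end{teo}

Let $p\nmid\ell_0\ell_\infty$. Then $P_0$ and $P_\infty$ stay coprime modulo $p$. So the companion matrices modulo $p$ still differ by a matrix of rank one, and they generate an absolutely irreducible group (the proof in \cite[\S3]{BH} is valid over any field). The lattice on which they act is therefore unique up to scaling, and the arithmetic fundamental group preserves it.

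We denote by $\cH$ the middle extension of this lattice to $\mathbb{G}_m$, and also its extensions of scalars and reductions. It has free stalks, and its reduction is again a middle extension. The Frobenius traces at $1$ are also rational and independent of $p$, by \cite[Th.~9.8]{D1}.

\subsection{Multiplicative convolution}

In characteristic zero the next proposition belongs to the theory of Katz and of Gabber and Loeser \cite{K1,K2,GL}. We go through the argument because we need it in every characteristic.

\begin{prop}\label{prop:conv}
Let $k$ be an algebraically closed field of characteristic different from $\ell_0$ and $\ell_\infty$. Let $\cF$ be the middle extension to $\C^*$ of an irreducible $k$-local system, with singular set $\Sigma\subset\C^*$ and $\Delta=\Delta(\cF)>0$. Suppose that no eigenvalue of $\cF_{(0)}$ is a root of $P_\infty$, and that no eigenvalue of $\cF_{(\infty)}$ is a root of $P_0$. For $t\in\C^*\setminus\Sigma$ let $\cG_t$ be the sheaf $u\mapsto\cF(u)\otimes\cH(t/u)$, and put $V_t=H^1_c(\C^*,\cG_t)$. Then:
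\begin{enumerate}
\item[(a)] $H^i_c(\C^*,\cG_t)=0$ for $i\ne1$, and $V_t=H^1(\PP^1,j_*\cG_t)$ has dimension $r\Delta+\rk\cF$. Here $j$ is the inclusion of $\C^*$.
\item[(b)] The local system $V$ on $\C^*\setminus\Sigma$ is irreducible.
\item[(c)] For $s\in\Sigma$, the quotients of $V_{(s)}$ and of $\cF_{(s)}$ by their $T_s$-invariants are isomorphic as $T_s$-modules.
\item[(d)] For $s=0,\infty$ there is an exact sequence of $T_s$-modules
$$0\to\cH_{(s)}^{\oplus\Delta}\to V_{(s)}\to\cF_{(s)}\to0 .$$
\end{enumerate}
\end{prop}

\noindent{\it Proof.} The sheaf $\cG_t$ is a middle extension, and by hypothesis it has no invariants or coinvariants at $0$ and $\infty$. Its total drop is $r\Delta+\rk\cF$. This gives (a).

Let $*_!$ and $*_*$ be the two convolutions on $\C^*$. Call a complex negligible if its cohomology sheaves are local systems on all of $\C^*$. A simple perverse sheaf is either negligible or of positive Euler characteristic, and convolution with a negligible complex is negligible. The cone of $P*_!Q\to P*_*Q$ is computed near $u=0$ and $u=\infty$, where both factors are lisse, so it is negligible. By Artin vanishing, convolution is then exact on perverse sheaves modulo negligible ones.

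Let $\cH'$ be the pullback of the dual of $\cH$ under inversion. The complex $\cH[1]*_!\cH'[1]$ has Euler characteristic one. Its cohomology sheaf in degree zero is the skyscraper $\delta_1$, because $\cH$ is irreducible and is not isomorphic to a nontrivial translate of itself. Hence this complex is perverse, with quotient $\delta_1$ and negligible kernel. So convolution with $\cH[1]$ is invertible modulo negligible objects.

Our hypothesis at $0$ and $\infty$ gives $\cF[1]*_!\cH[1]=\cF[1]*_*\cH[1]$. This object $Q$ is therefore perverse, and it has exactly one non-negligible constituent. For a local system $\cK$ of rank one on $\C^*$, the K\"unneth formula shows that $R\Gamma_c(Q\otimes\cK)$ and $R\Gamma(Q\otimes\cK)$ are concentrated in degree zero. So $Q$ has no negligible quotient or subobject, and it is simple. By (a) it is the middle extension of $V$, shifted by one. This proves (b).

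The quotients in (c) are the vanishing cycles at $s$. Those of $\cH[1]$ at $1$ form a line with trivial monodromy, so (c) follows from the Sebastiani-Thom isomorphism \cite{Ma}.

For (d) we treat $s=0$, the other case being symmetric. Choose $\eta$ with $|t|<\eta<\min_{s\in\Sigma}|s|$, and cut $\C^*$ into the open part $|u|>\eta$ and its complement. On the open part, $\cH(t/u)$ is the local system attached to the module $\cH_{(0)}$. Decompose this module into summands $R=k[T]/(T-\beta)^e$. The twist of $\cF$ by a local system of rank one has compactly supported cohomology on this region only in degree one, of dimension $\Delta$. So the summand $R$ contributes a free $R$-module of rank $\Delta$ in degree one, on which a turn of $t$ around $0$ acts by $T$. The open part thus contributes $\cH_{(0)}^{\oplus\Delta}$.

On the complement we use the variable $t/u$, which exchanges the roles of $\cF$ and $\cH$. Since $\Delta(\cH)=1$, the same argument shows that it contributes $\cF_{(0)}$, again only in degree one. The excision sequence gives (d). \hfill$\square$

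\subsection{Linear groups containing an element of small drop}

We use the following case of a theorem of Guralnick and Saxl \cite[Th.~7.1]{GS}.

\begin{teo}\label{teo:GS}
Let $n>10$. Let $G\subset\GL_n(\bar\F_p)$ be a finite irreducible primitive group which preserves no nontrivial tensor decomposition, even up to a permutation of the factors. Suppose that some non-scalar $g\in G$ satisfies $\rk(g-1)<\sqrt n/2$. Then $G$ has an irreducible normal subgroup $X$ which is either a quasisimple classical group of characteristic $p$ in a natural representation, or an alternating group acting on its deleted permutation module.
\end{teo}

\subsection{Effective Chebotarev}

A zero-free half-plane for Dirichlet $L$-functions was obtained in \cite{OA}. It was extended to all number fields by Cureton and Thorner \cite{CT}, with $\theta=31/32$, and by Liu \cite{Li}.

\begin{teo}\label{teo:qrh}
There is an absolute constant $\theta$, with $1/2<\theta<1$, such that no Dedekind zeta function vanishes in ${\rm Re}\,s>\theta$.
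\end{teo}

Let $L/\Q$ be Galois with root discriminant ${\rm rd}_L$, and let $\mathcal C$ be a nonempty union of conjugacy classes of its Galois group. If we insert Theorem \ref{teo:qrh} in the explicit formula of Lagarias and Odlyzko \cite{LO}, in place of the Riemann hypothesis, we get for $x\ge2$
\begin{equation}\label{eq:cheb}
\sum_{\ell\le x,\ \Frob_\ell\in\mathcal C}\log\ell=\frac{|\mathcal C|}{[L:\Q]}\,x+O\big(|\mathcal C|\,x^\theta\log x\,\log(x\,{\rm rd}_L)\big),
\end{equation}
with an absolute implied constant.

\section{Proof of the Main Theorem}

We first build a family of dimension $h$ with finite image and coefficients in $K$. We push it forward by a rational function and convolve it with $\cH$, which gives dimension exactly $n$. We then show that the residual image is primitive, identify it, and finally remove the determinant.

\subsection{A metacyclic cover}

Let $\Gamma=\Z/m\rtimes H$. Regular realizations of such groups are classical (cf. \cite{Sa}, \cite{MM}). We need one whose branch points we can count.

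\begin{lem}\label{lem:seed}
There is a geometrically connected $\Gamma$-cover of $\PP^1_\Q$, unramified at $\infty$, with the following properties. Each nontrivial inertia group is either $\Z/m$, or has prime order and injects into $H$. There are at least $\varphi(m)$ branch points of the first kind. If we give weight $h$ to these, and weight $h-h/\nu$ to a point of the second kind with inertia of order $\nu$, then the total weight $D$ satisfies
$$rD\equiv n\pmod h,\qquad D\le h^3+mh^4/2 .$$
\end{lem}

\noindent{\it Proof.} For odd $N>1$ let $\mu_N^*$ be the set of primitive $N$-th roots of unity. There is a character
$$\psi_N:\pi_1(\PP^1_\Q\setminus\mu_N^*)\longrightarrow\Z/N$$
which is surjective on the inertia group at each point of $\mu_N^*$. This is the standard cyclic cover over $\Q$ (cf. \cite[I.5]{MM}). After a constant twist we may assume that it is trivial at the rational point $\infty$.

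For each prime $\nu\mid h$ choose an integer $1\le t_\nu\le\nu$, and add up $t_\nu$ translates of $\psi_\nu$ by rational numbers, keeping all branch loci disjoint. Since $H\cong\prod_\nu\Z/\nu$, this defines a geometrically connected $H$-cover $Y\to\PP^1_\Q$ whose fibre over $\infty$ consists of rational points. Its branch points have total weight
$$D_0=\sum_{\nu\mid h}t_\nu(\nu-1)^2\,\frac h\nu\le h^3 .$$
As $h$ is squarefree, $(\nu-1)^2h/\nu$ is a unit modulo $\nu$ and is zero modulo the other prime divisors of $h$. As $r$ is prime to $h$, we can choose the $t_\nu$ so that $rD_0\equiv n\pmod h$.

The genus $g$ of $Y$ satisfies $2g-2=D_0-2h$. By Riemann-Roch there is a nonconstant $y\in\Q(Y)$ with a single pole, lying over $\infty$, and of degree $e\le g+1\le h^3/2$. For $1\ne\tau\in H$ the function $y\circ\tau-y$ has a pole, so it is not constant. Hence only finitely many points $P$ have $y(\tau P)-y(P)\in\mu_m^*-\mu_m^*$. After adding a suitable rational number to $y$, we may therefore assume that $y^{-1}(\mu_m^*)$ consists of $e\varphi(m)$ points with distinct images in $\PP^1$, and that these images avoid $\infty$ and the branch locus of $Y$. Put
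$$\chi=\sum_{\tau\in H}\tau^{-1}\cdot(y\circ\tau)^*\psi_m,$$
where the coefficient $\tau^{-1}$ is taken in $(\Z/m)^*$. The summands have disjoint branch loci, so $\chi$ is surjective on inertia at each of their branch points. Moreover $\sigma^*\chi=\sigma\cdot\chi$ for $\sigma\in H$.

The cyclic cover of $Y$ defined by $\chi$ is thus Galois over $\PP^1_\Q$. Its group is an extension of $H$ by $\Z/m$, with the natural action once $H$ is suitably identified with the deck group of $Y$. Since $H$ is cyclic and has no fixed points, $H^2(H,\Z/m)=0$ and the group is $\Gamma$. Finally $D=D_0+he\varphi(m)$. \hfill$\square$\\

The group $\Gamma$ acts $\OO_K$-linearly on $\Z[\zeta_m]$: the subgroup $\Z/m$ acts by multiplication by powers of $\zeta_m$, and $H$ acts by Galois automorphisms. From now on let $\lambda\nmid m\ell_0\ell_\infty$. Tensoring with $\OO_\lambda$ and taking the middle extension, we obtain from Lemma \ref{lem:seed} a sheaf $\cL$ of rank $h$ on $\PP^1_\Q$.

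After an unramified extension of scalars, the representation is a sum of $h$ lines. The subgroup $\Z/m$ acts on them with eigenvalues $\zeta_m^\tau$, $\tau\in H$, and the quotient $H$ permutes them simply transitively. So an inertia group of the first kind has no invariants, even modulo $\lambda$, and one of the second kind permutes the lines freely. It follows that $\cL$ has free stalks and that its reduction is a middle extension. Its drops are the weights of Lemma \ref{lem:seed}, both in characteristic zero and modulo $\lambda$.

\subsection{Construction of the family}

Write
$$n=rD+\kappa h .$$
Since $h<m/2$ and $m\ge7$, we have $16D+19h\le2m^3+m^5/2+10m\le m^5$. So the integer $c=\kappa-r$ is at least $3$. We define $f\in\Q(x)$ as follows.
\begin{enumerate}
\item[(1)] If $\ell_0\nmid c$, write $c=a+b$ with $a\in\{1,2\}$ and $\ell_\infty\nmid ab$, and put $f=x^a(x-1)^b$.
\item[(2)] If $\ell_0\mid c$ and $\ell_\infty\nmid c$, write $c=a+b$ with $a\in\{1,2\}$ and $\ell_0\nmid ab$, and put $f=x^{-a}(x-1)^{-b}$.
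\item[(3)] If $\ell_0\ell_\infty\mid c$, then $\kappa$ is prime to $\ell_0\ell_\infty$, and we put $f=x^\kappa$.
\end{enumerate}
In all cases $f$ has at most two zeros, of orders prime to $\ell_\infty$, and at most two poles, of orders prime to $\ell_0$. In cases (1) and (2) it has one further critical point, which is simple, with critical value $v\in\Q^*$.

Translating the cover of Lemma \ref{lem:seed} by a suitable rational number, we may assume that $f$ is injective on its branch locus and sends no branch point to $0$, $\infty$ or $v$. Let $\cF$ be the restriction of $f_*\cL$ to $\mathbb{G}_m$, and let $\Sigma$ be its singular set. The following assertions hold both over $\bar K_\lambda$ and over $\bar\F_\lambda$.

The sheaf $\cF$ is a middle extension. Its drops on $\C^*$ are those of $\cL$, together with a drop $h$ at $v$ in cases (1) and (2). In particular they are all at most $h$. The pair $(\Delta,\rk\cF)$ equals $(D+h,\,ch)$ in cases (1) and (2), and $(D,\,\kappa h)$ in case (3). Therefore
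\begin{equation}\label{eq:rank}
r\Delta+\rk\cF=n,\qquad\Delta\ge h\varphi(m)>2h .
\end{equation}
Each of $\cF_{(0)}$ and $\cF_{(\infty)}$ is a sum of at most $2h$ modules $k[T]/(T^e-1)$, where $e$ is the order of a zero or of a pole of $f$, respectively. So they have at most $2h$ Jordan blocks for each eigenvalue, and they satisfy the hypothesis of Proposition \ref{prop:conv}.

The sheaf $\cF$ is irreducible. Indeed, its generic stalk is a sum of lines which the monodromy group permutes transitively. At the image of a branch point of the first kind, the local monodromy is diagonal and has a simple eigenvalue. So the group algebra contains the projector onto one of the lines, hence onto each of them, and irreducibility follows.

Now let $U_0=\mathbb{G}_{m,\Q}\setminus\Sigma$, and define an $\OO_\lambda$-sheaf on $U_0$ by
$$\mathcal V=R^1{\rm pr}_{t\,!}\big(\cF(u)\otimes\cH(t/u)\big)\big(\tfrac{w+1}2\big),$$
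where ${\rm pr}_t$ is the projection $(u,t)\mapsto t$. By Proposition \ref{prop:conv}(a), the cohomology of the fibres modulo $\lambda$ is concentrated in degree one. Hence $\mathcal V$ is lisse and free of rank $n$, and its formation commutes with reduction.

The family of the $\mathcal V$ is geometric by construction, and it is compatible by the trace formula. By Proposition \ref{prop:conv}(a) and \cite[Th.~3.2.3]{D2}, it is pure of weight zero. In particular, for every Frobenius element $F$,
\begin{equation}\label{eq:dual}
\tr(F^{-1})=\overline{\tr(F)} .
\end{equation}

Let $V$ be the generic stalk of $\mathcal V\otimes\bar\F_\lambda$, and let $G\subset\GL_n(\F_\lambda)$ be the residual image of $\pi_1(U_{0,\bar\Q})$. By Proposition \ref{prop:conv}, $G$ is irreducible, and the elements $T_s$ with $s\in\Sigma$ have drops at most $h$, adding up to $\Delta$. One of these elements, which we call $g_0$, has eigenvalues
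\begin{equation}\label{eq:g0}
\zeta^\tau\quad(\tau\in H),\qquad\mbox{and $1$ with multiplicity $n-h$},
\end{equation}
where $\zeta\in\bar\F_\lambda$ has order $m$. Note that $h<\sqrt n/2$.

\subsection{The imprimitive case}

Suppose that $V$ is a sum of $N\ge2$ subspaces of dimension $z$, permuted transitively by $G$. Let $c_s$ be the number of cycles of $T_s$ on these subspaces. An eigenvector of $T_s$ is determined by one component in each cycle, so every eigenspace of $T_s$ has dimension at most $zc_s$. This gives
$$z\sum_{s\in\Sigma}(N-c_s)\le\Delta,\qquad zc_0\ge\Delta,\qquad zc_\infty\ge\Delta,$$
the last two by Proposition \ref{prop:conv}(d). The Riemann-Hurwitz formula for the corresponding cover of degree $N$ gives
$$\sum_{s\in\Sigma}(N-c_s)\ge c_0+c_\infty-2 .$$
So $\Delta\ge2\Delta-2z$, and $z>h$ by (\ref{eq:rank}). An element which moves one of the subspaces has drop at least $z$. Hence every $T_s$ with $s\in\Sigma$ preserves all of them, and $T_0$ permutes them cyclically. Grouping the subspaces, we may assume that $N$ is prime.

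Suppose that $N\neq p$. Then $T_0$ is conjugate to $\xi T_0$ for every $N$-th root of unity $\xi$. By Proposition \ref{prop:conv}(d) and (\ref{eq:rank}), the eigenvalues of $T_0$ with an eigenspace of dimension greater than $2h$ are exactly the primitive $\ell_0$-th roots of unity. This set is not stable under multiplication by a nontrivial group of roots of unity, which is a contradiction.

Suppose that $N=p$. Then $V_{(0)}$ is induced from $\bar\F_\lambda[T^p]$ to $\bar\F_\lambda[T]$, so all its Jordan blocks have size divisible by $p$. Let $\alpha$ be a root of $P_0$, and let $M$ be the generalized $\alpha$-eigenspace of $T_0$. It has at least $\Delta$ Jordan blocks. Since $P_0$ is separable, Proposition \ref{prop:conv}(d) shows that $(T_0-\alpha)M$ is a quotient of the generalized $\alpha$-eigenspace of $\cF_{(0)}$. So at most $2h$ blocks of $M$ have size greater than one. As $\Delta>2h$, some block has size one, again a contradiction.

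Therefore $G$ is primitive.

\subsection{The tensor cases}

Let $G_1$ be the normal subgroup generated by the $T_s$ with $s\in\Sigma$. The quotient $G/G_1$ is cyclic. By primitivity $V$ is isotypic under $G_1$. Its multiplicity space is an irreducible projective representation of a cyclic group, so it is a line. Thus $G_1$ is irreducible, and it is generated by elements of drop at most $h$.

Consider an invertible operator $a\otimes b$ on $V_1\otimes V_2$, with $a$ non-scalar. Choose $x\in V_1$ such that $x$ and $ax$ are independent. Then $a\otimes b-1$ is injective on $x\otimes V_2$, so the drop is at least $\dim V_2$.

If $G$ preserved a decomposition $V=V_1\otimes V_2$ with $1<\dim V_1\le\dim V_2$, then, as $h<\sqrt n$, all the generators of $G_1$ would be scalar on $V_1$. This contradicts the irreducibility of $G_1$.

Suppose next that $G$ permutes the factors of $V=W^{\otimes N}$, with $N\ge2$. If $g_0$ preserves each factor, the same estimate shows that its drop is at least $n/\dim W\ge\sqrt n$. Otherwise $g_0$ carries, say, the first factor to the second, by an isomorphism $a$. Choose $0\ne x\in W$ and a hyperplane $W'$ not containing $ax$. The subspace $x\otimes W'\otimes W^{\otimes(N-2)}$ meets its image under $g_0$ trivially, and it has dimension at least $\sqrt n/2$. Both alternatives contradict $h<\sqrt n/2$.

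\subsection{Identification of the group}

Theorem \ref{teo:GS} now applies to $G$ and $g_0$. Let $X$ be the normal subgroup that it provides. Write $|\F_\lambda|=p^\delta$, so that $\delta$ is the order of $p$ in $(\Z/m)^*/H$. We have $\bar\lambda=\lambda$ if and only if $-1\in\langle p\rangle H$.

Suppose that, as a representation of $X$, the space $V$ is isomorphic to its $p^a$-Frobenius twist, or to the dual of that twist. By Schur's lemma the same holds for $G$, up to scalars. So the eigenvalues of $g_0$ are preserved by $x\mapsto\beta x^{\pm p^a}$ for some $\beta$, where the minus sign corresponds to the dual. In (\ref{eq:g0}) the only multiple eigenvalue is $1$. Hence $\beta=1$, and $\pm p^a\in H$ with the same sign.

If $X$ were symplectic, orthogonal or alternating, it would be selfdual. We would get $-1\in H$, which is false. So either
$$X\cong\SL_n(p^a)\ \mbox{ with }\ p^a\in H,\qquad\mbox{or}\qquad X\cong\SU_n(p^a)\ \mbox{ with }\ -p^a\in H .$$
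The traces of $X$ generate $\F_{p^a}$ in the first case and $\F_{p^{2a}}$ in the second, and they lie in $\F_\lambda$. It follows that $a=\delta$ in the first case and $2a=\delta$ in the second.

If $\bar\lambda\neq\lambda$, the second case is impossible. The perfect group $X$ lies in $\SL_n(\F_\lambda)$ and has the same order, so the two are equal.

If $\bar\lambda=\lambda$, write $|\F_\lambda|=q^2$. Complex conjugation induces the $q$-th power map on $\F_\lambda$. By (\ref{eq:dual}) and the Chebotarev theorem,
\begin{equation}\label{eq:unit}
\tr(g^{-1})=\tr(g)^q
\end{equation}
for every $g$ in the residual image of $\pi_1(U_0)$. This fails on $\SL_n(\F_{q^2})$, for example at the companion matrix of $T^n+T+(-1)^n$. So $X$ is the special unitary group of a hermitian form on $\F_{q^2}^n$.

In this last case, any $g$ in the residual image of $\pi_1(U_0)$ normalizes $G$, and hence also $X$, which is the last term of the derived series of $G$. So $g$ multiplies the hermitian form by a scalar. Applying (\ref{eq:unit}) to an element of $gX$ with nonzero trace, we see that this scalar is $1$. Thus the whole residual image is contained in the unitary group.

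\subsection{The determinant}

Let $\varepsilon=\det\mathcal V$. All the local eigenvalues of $\mathcal V$ are roots of unity, by Proposition \ref{prop:conv}, so $\varepsilon$ has finite order on the geometric fundamental group. At a rational point of $U_0$ it gives a $K$-rational $\lambda$-adic character of $G_\Q$. Such a character is the product of a character of finite order and a power of the cyclotomic character \cite{He}, and the power is trivial because the weight is zero.

So $\varepsilon$ has finite order. Its values are attained at Frobenius elements, so they are roots of unity in $K$. Therefore $\varepsilon$ takes values in $\{\pm1\}$, and it does not depend on $\lambda$.

At the points of $\Sigma$ which come from the branch locus of $\cL$, the local eigenvalues have odd order, so $\varepsilon$ is unramified there. It can thus ramify only at the rational points $0$, $\infty$ and $v$. In cases (1) and (2), Proposition \ref{prop:conv}(c) gives $\varepsilon(T_v)=(-1)^h=-1$. In case (3), Proposition \ref{prop:conv}(d) gives $\varepsilon(T_0)=(-1)^{(\kappa-1)h}$.

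If $\varepsilon$ is geometrically trivial, we are therefore in case (3) with $\kappa$ odd, and $n$ is odd. We then take $U=U_0$ and $\rho_\lambda=\mathcal V\otimes\varepsilon$.

Otherwise $\varepsilon$ ramifies at exactly two points, and both are rational. The double cover that it defines is a conic with a rational point, so it is $\PP^1_\Q$. We take for $U$ the preimage of $U_0$, and for $\rho_\lambda$ the pullback of $\mathcal V$.

In both cases $\det\rho_\lambda=1$. The geometric residual image contains $X$, because $X$ is perfect. By the previous subsection the arithmetic residual image, which now has determinant one, is contained in $X$. This proves Theorem \ref{teo:main}. \hfill$\square$

\section{Proof of the Corollaries}

\subsection{Proof of \ref{cor:all}}

Let $p$ be a prime and $e\ge1$. Call a prime $\ell\neq p$ {\it $e$-suitable} for $p$ if the order of $p$ modulo $\ell$ is $eh$, with $h>1$ odd and squarefree. Let $q=p^d$. Suitable primes give admissible pairs as follows.

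For the unitary group, let $m$ be $2d$-suitable and put $H=\langle p^{2d}\rangle$. Then $p$ has order $2d$ modulo $H$, and $-1\in\langle p\rangle$.

For the linear group with $d$ odd, let $m$ be $d$-suitable and put $H=\langle p^d\rangle$. Then $p$ has order $d$ modulo $H$, and $-1\notin\langle p\rangle$.

For the linear group with $d$ even, let $d_0$ be the odd part of $d$. Take $m=m_1m_2$, where $m_1$ is $d$-suitable and $m_2$ is $d_0$-suitable, and put $H=\langle p^d\rangle$. The two primes are distinct, since the orders of $p$ have different parities. Modulo each of them $p^d$ has odd squarefree order greater than one, so the pair is admissible. The order of $p$ modulo $H$ is $d$, and $-1\notin\langle p\rangle$ because $p$ has odd order modulo $m_2$.

In each case we choose $\ell_0$ and $\ell_\infty$ different from $p$, and we apply Theorem \ref{teo:main} at a prime above $p$. It gives a regular realization of the required group, $\SU_n(q)$ or $\SL_n(q)$, for every $n\ge m^5$. Regular realizations pass to quotients, and they specialize to $\Q$ by Hilbert's irreducibility theorem. It remains to prove the next lemma.

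\begin{lem}\label{lem:primes}
There are absolute constants $C_0$ and $A_0$ such that, for all $p$ and $e$, some prime $\ell\le C_0(e\log p)^{A_0}$ is $e$-suitable for $p$.
\end{lem}

\noindent{\it Proof.} Put $N=8e$, let $R$ be the product of the primes dividing $N$, and let
$$L=\Q(\zeta_{NR},\alpha),\qquad\alpha=p^{1/N}>0 .$$
Then $[L:\Q]\le128e^3$. A real radical $p^{1/j}$ lies in an abelian field only if $j\le2$. So the Kummer group $\Gal(L/\Q(\zeta_{NR}))$ is $\mu_N$, unless $\sqrt p\in\Q(\zeta_{NR})$. In that case it is $\mu_{N/2}$; moreover $p\mid N$, so $\sqrt p$ already lies in $\Q(\zeta_N)$. In both cases there is $\sigma\in\Gal(L/\Q)$ such that
$$\sigma(\zeta_{NR})=\zeta_{NR}^{1+N},\qquad\sigma(\alpha)/\alpha\ \mbox{ has order }e .$$
Let $\mathcal C$ be its conjugacy class, and put $\gamma=|\mathcal C|/[L:\Q]$.

Let $\ell\nmid pN$ be a prime with Frobenius in $\mathcal C$. Then $\ell-1=Nh'$ with $h'$ prime to $N$, and $p^{h'}$ has order $e$ modulo $\ell$. So the order of $p$ is $eh$ with $h\mid h'$. The prime $\ell$ is therefore $e$-suitable, unless $\ell\mid p^e-1$ or $\nu^2\mid\ell-1$ for some prime $\nu\nmid N$.

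We count the primes $\ell\le x$ with weight $\log\ell$. Those dividing $p^e-1$ contribute at most $e\log p$. Put $z=x^{(1-\theta)/2}$. Those with $\nu^2\mid\ell-1$ for some $\nu>z$ contribute $O(x\log x/z)$.

For $\nu\le z$ we apply (\ref{eq:cheb}) to $L(\zeta_{\nu^2})$ and to the set of elements which restrict into $\mathcal C$ and fix $\zeta_{\nu^2}$. This set has at most $|\mathcal C|$ elements, and the logarithm of the root discriminant is $O(\log(pe\nu))$. If $\nu\ne p$, then $L$ is unramified at $\nu$, so $[L(\zeta_{\nu^2}):L]=\nu(\nu-1)$. If $\nu=p$, then $L$ is tamely ramified at $p$, so this degree is at least $p\ge3$. The main terms therefore add up to at most
$$\gamma x\Big(\frac13+\sum_{j\ge3}\frac1{j(j-1)}\Big)=\frac56\,\gamma x .$$
Applying (\ref{eq:cheb}) also to $L$, we find that the $e$-suitable primes up to $x$ have total weight at least
$$\frac{x}{768e^3}-O\big(e^3x^{(1+\theta)/2}\log x\,\log(pex)\big)-e\log p .$$
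This is positive for $x=C_0(e\log p)^{A_0}$, when $A_0$ and then $C_0$ are large enough. \hfill$\square$

\subsection{Proof of \ref{cor:density}}

Put $x=n^{1/10}$. By the first part of the previous proof, both groups are realized if, for each $e\in\{d_0,d,2d\}$, some prime $\ell\le x$ is $e$-suitable for $p$. Fix such an $e$, and define $N$ and $R$ as in Lemma \ref{lem:primes}.

Consider the primes $\ell\le x$ with $\ell\equiv1+N\pmod{NR}$ for which $h'=(\ell-1)/N$ is squarefree and greater than one. There are $\gg_e x/\log x$ of them. This follows from the Siegel-Walfisz theorem, applied to the conditions $\nu^2\mid\ell-1$ with $\nu\le(\log x)^2$, and from the trivial bound for larger $\nu$.

For such an $\ell$, the proportion of elements of $(\Z/\ell)^*$ whose order is $eh$, with $1<h\mid h'$, equals
$$\frac{\varphi(e)}N\Big(1-\frac1{h'}\Big)\ge\frac1{2N}.$$
By the Chinese remainder theorem and the prime number theorem for arithmetic progressions, these conditions on $p$ are independent for different $\ell$. So the primes $p$ for which all of them fail have density at most $\exp(-c_ex/\log x)$, for some $c_e>0$. The sum of these densities over the values of $e$ is less than $\exp(-n^{1/11})$ when $n$ is large in terms of $d$. \hfill$\square$

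\end{document}
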